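\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\e}{\epsilon}
\newcommand{\sq}{\mathsf q}
\newcommand{\spp}{\mathsf p}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sO}{\mathsf O}
\newcommand{\R}{\mathbb R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\bf Bilinear equations for quantum curves\\ and the ABJ matrix model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

A.\,Grassi, Y.\,Hatsuda and M.\,Mari\~no \cite{GHM1} conjectured that the
grand partition functions of the ABJ matrix models of consecutive ranks
satisfy bilinear equations. G.\,Bonelli, A.\,Grassi and A.\,Tanzini
\cite{BGT2} conjectured more generally that the spectral determinant of the
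quantum curve of local $\mathbb P^1\times\mathbb P^1$ is a $\tau$-function of
a $q$-Painlev\'e equation, and T.\,Nosaka \cite{N1}, \cite{N2} proposed
extensions with mass parameters. To our knowledge these statements have been
tested on finitely many coefficients, and proved only in the differential
limit. In this paper we prove them for all positive values of the Planck
constant. We obtain in fact a bilinear equation for a family of quantum curves
of arbitrary genus, whose Newton polygons are parallelograms.

The method is the one by which M.\,Noumi and Y.\,Yamada \cite{NY} treated the
Okamoto polynomials. One takes a solution of the modified KP hierarchy, and a
similarity condition turns the hierarchy into a Painlev\'e equation. Our
solution is a Fredholm determinant instead of a Schur function, and its
similarity condition comes from a shift of the contour of
integration.\footnote{We state the conjectures for determinants normalized to
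be $1$ at the origin. They are consequences of the conjectural formula of
\cite{GHM2} for spectral determinants in terms of topological strings. That
formula is neither used nor proved here.}

\section{A family of quantum curves}

Throughout the paper $k$ is a positive real number, and we set $\e=\pi i/k$.
For a canonical pair $\sq,\spp$ with $[\sq,\spp]=i\hbar$, $\hbar=\pi k$, we
consider the {\em quantum curve}
\begin{equation}\label{curve}
\sO=e^{ks/2}(e^{\sq}+e^{-\sq})+e^{-ks/2}(e^{\spp}+e^{-\spp})
+\sum_{j=1}^r\kappa_j\,e^{\lambda_j\sq+\mu_j\spp}.
\end{equation}
We write $\lambda_j=\theta_j+\eta_j$, $\mu_j=\theta_j-\eta_j$, and assume that
\begin{equation}
|\Re\theta_j|<\tfrac12,\qquad |\Re\eta_j|<\tfrac12\qquad(j=1,\ldots,r).
\end{equation}
For real exponents, this means that the points $(\lambda_j,\mu_j)$ lie inside
the square with vertices $(\pm1,0)$, $(0,\pm1)$. Any parallelogram can be
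brought to this square by an affine map. Note that the four vertices are the
only boundary points which occur in \eqref{curve}. We denote by $\sO_0$ the
operator \eqref{curve} with $\kappa=0$.

Let $\Phi(x)$ be Faddeev's quantum dilogarithm, normalized as in the Appendix.
We introduce the functions
\begin{align}
w_\alpha(x)&=e^{k\alpha x/2}\,
\frac{\Phi(x+\pi i\alpha)}{\Phi(x-\pi i\alpha)},\label{defw}\\
V_j(x;s)&=e^{k\eta_jx}\,w_{\frac12+\theta_j}(x+s)\,w_{\frac12-\theta_j}(x-s),
\label{defV}
\end{align}
and set $d=\pi(\frac12-\max_j|\Re\theta_j|)$. By Lemma \ref{lemw}, each
$V_j(x;s)$ is holomorphic in the domain
\begin{equation}\label{domain}
|\Im x|+|\Im s|<d+\pi/k.
\end{equation}
It decays exponentially as $\Re x\to\pm\infty$, locally uniformly in $\Im x$
and $s$. By the {\em spectral determinant} of \eqref{curve} we mean the
Fredholm series
\begin{equation}\label{Xi}
\begin{split}
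\Xi(s;\kappa)=\sum_{N\ge0}\frac1{N!}\sum_{j_1,\ldots,j_N}\int_{\R^N}
&\det\left(\frac1{2\cosh\frac12(x_m-x_n-\pi i\theta_{j_m}-\pi i\theta_{j_n})}
\right)_{m,n=1}^N\\
&\times\prod_{n=1}^N\kappa_{j_n}V_{j_n}(x_n;s)\,\frac{dx_n}{2\pi}.
\end{split}
\end{equation}
The entries of the determinant are bounded. Hence Hadamard's inequality shows
that $\Xi(s;\kappa)$ is entire in $\kappa=(\kappa_1,\ldots,\kappa_r)$ and
holomorphic for $|\Im s|<d+\pi/k$.

\medskip
We explain how \eqref{Xi} arises from \eqref{curve}. Let $\sx$ be the
multiplication by $x$ and $\sy=-2\pi i\,d/dx$, and take $\sq=(\sy+k\sx)/2$,
$\spp=(\sy-k\sx)/2$. If we set
\[
P_s(x)=\exp\Bigl(\frac{kx}4+\frac{ksx}{2\pi i}\Bigr)
\frac{\Phi(x+s+\pi i/2)}{\Phi(x-s-\pi i/2)},
\]
then
$P_s(x+\pi i\theta)P_{-s}(x-\pi i\theta)
=w_{\frac12+\theta}(x+s)\,w_{\frac12-\theta}(x-s)$.
We apply this with $\theta=\theta_j$ and with $\theta=\pm\frac12$. Since
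$w_0=1$ and $w_1(x)=1/(2\cosh\frac{kx}2)$, we obtain the identity of difference
operators
\begin{equation}\label{gauge}
P_s(\sx)\,\sO\,P_{-s}(\sx)=2\cosh\frac\sy2
+\sum_{j=1}^r\kappa_j\,e^{\theta_j\sy/2}\,V_j(\sx;s)\,e^{\theta_j\sy/2}.
\end{equation}
The operator $e^{\theta\sy}/(2\cosh\frac\sy2)$ has the kernel
$1/(4\pi\cosh\frac12(x-x'-2\pi i\theta))$. Thus \eqref{Xi} is the Fredholm
expansion of $\det(\sO_0^{-1}\sO)$ in the gauge \eqref{gauge}.

This computation is due to R.\,Kashaev, M.\,Mari\~no and S.\,Zakany
\cite{KMZ}. They showed that, for real $s$, the operator $\sO_0^{-1}$ is of
trace class and is unitarily equivalent to
$P_{-s}(\sx)(2\cosh\frac\sy2)^{-1}P_s(\sx)$. In the case $r=1$,
$\lambda_1=\mu_1=0$ we have therefore
\begin{equation}\label{F0}
\Xi(s;\kappa)=\det(1+\kappa\,\sO_0^{-1})\qquad(s\in\R).
\end{equation}
In the other cases we take \eqref{Xi} as the definition. For curves of higher
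genus, compare \cite{BGT1}.

\section{Bilinear equations}

In what follows, $e^{\pi i\lambda}\kappa$ stands for the vector
$(e^{\pi i\lambda_j}\kappa_j)_{j=1}^r$, and similarly for $\mu$.

\begin{thm}\label{main}
For $|\Im s|<d$ and for all $\kappa\in\mathbb C^r$, the spectral determinant
satisfies
\begin{equation}\label{bil}
\begin{split}
&(e^s+e^{-s})\;\Xi(s-\e;i\kappa)\;\Xi(s+\e;-i\kappa)\\
&\quad=e^{-s}\,\Xi(s;e^{\pi i\lambda}\kappa)\,\Xi(s;e^{-\pi i\lambda}\kappa)
+e^{s}\,\Xi(s;-e^{\pi i\mu}\kappa)\,\Xi(s;-e^{-\pi i\mu}\kappa).
\end{split}
\end{equation}
\end{thm}

We first specialize this to local $\mathbb P^1\times\mathbb P^1$. Its quantum
curve
\[
\sO_{\mathbb F_0}=e^{\sq}+m\,e^{-\sq}+e^{\spp}+e^{-\spp},\qquad m=e^{2ks},
\]
is unitarily equivalent to $e^{ks/2}\sO_0$ for real $s$. By \eqref{F0}, the
functions
\[
\tau_n(s)=\det\bigl(1+(-1)^n\kappa\,\sO_{\mathbb F_0}^{-1}\bigr)
=\Xi\bigl(s;(-1)^ne^{-ks/2}\kappa\bigr)\qquad(n\in\mathbb Z/2\mathbb Z)
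\]
continue holomorphically to the strip $|\Im s|<\pi/2+\pi/k$. Since
$e^{k\e/2}=i$, Theorem \ref{main} gives the conjecture of \cite{BGT2}.

\begin{cor}\label{corP}
For any $\hbar>0$ and $|\Im s|<\pi/2$, we have
\begin{equation}\label{qP}
(1+e^{2s})\,\tau_n(s+\e)\,\tau_n(s-\e)=\tau_n(s)^2+e^{2s}\,\tau_{n+1}(s)^2 .
\end{equation}
Consequently $G=e^{2s}\tau_1^2/\tau_0^2$ solves the $q$-Painlev\'e III equation
\[
G(s+\e)\,G(s-\e)=\left(\frac{G(s)+e^{4s}}{G(s)+1}\right)^2 .
\]
\end{cor}

Next we take $r=L-1$, $\lambda_j=2j/L-1$ and $\mu_j=0$, for an integer
$L\ge2$. Then \eqref{curve} is the curve of the relativistic Toda chain with
$L$ particles, that is, the mirror curve of the geometry $Y^{L,0}$. Set
\[
\tau_n(s)=\Xi\bigl(s;(e^{ks/2}e^{2\pi ijn/L}\kappa_j)_{j=1}^{L-1}\bigr)
\qquad(n\in\mathbb Z/L\mathbb Z).
\]
We apply \eqref{bil} to the negative of the vector appearing in this formula.

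\begin{cor}\label{corT}
For any values of $\kappa_1,\ldots,\kappa_{L-1}$ and for $|\Im s|<\pi/L$, these
functions satisfy the $q$-Toda equations
\begin{equation}
(1+e^{-2s})\,\tau_n(s+\e)\,\tau_n(s-\e)
=\tau_n(s)^2+e^{-2s}\,\tau_{n+1}(s)\,\tau_{n-1}(s).
\end{equation}
\end{cor}

\noindent{\em Remark.}\quad
Up to normalization, these are the equations of \cite{BGM}. Their appearance
in the ABJ matrix model, where only one $\kappa_j$ is nonzero, was conjectured
in \cite{N1}. In the differential limit, the corresponding statements follow
from the work of C.\,A.\,Tracy and H.\,Widom \cite{TW}, \cite{W}; see
\cite{BGT1}.

\medskip
For local $\mathbb P^1\times\mathbb P^1$, equation \eqref{bil} splits into two
factors. In this case the weight $V_1(x;s)$ is even in $x$, and the kernel
$K(x,y)=1/(2\cosh\frac{x-y}2)$ is the sum of its even and odd parts
\begin{equation}\label{Kpm}
K_\pm(x,y)=\frac{g_\pm(x)\,g_\pm(y)}{\cosh x+\cosh y},\qquad
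g_+(x)=\cosh\frac x2,\quad g_-(x)=\sinh\frac x2 .
\end{equation}
Let $\Xi^\pm(s;\kappa)$ be the series \eqref{Xi} with $K_\pm$ in place of $K$,
so that $\Xi=\Xi^+\Xi^-$.

\begin{thm}\label{wron}
Suppose that $r=1$ and $\lambda_1=\mu_1=0$. Then, for $|\Im s|<\pi/2$,
\begin{equation}\label{wr}
(1\pm ie^s)\;\Xi^\pm(s+\e;-i\kappa)\;\Xi^\mp(s-\e;i\kappa)
=\Xi(s;\kappa)\pm ie^s\,\Xi(s;-\kappa).
\end{equation}
\end{thm}

\noindent
At the values $s=s_M$ of the next section, these are the Wronskian-like
relations conjectured in \cite{GHM1}. Their counterparts for Nekrasov
functions were studied by M.\,Bershtein and A.\,Shchechkin \cite{BS}. The proof
of Theorems \ref{main} and \ref{wron} is postponed to Section 4.

\section{The ABJ matrix model}

In this section $r=1$, and $\theta$, $\eta$ are purely imaginary. As before,
$\lambda=\theta+\eta$ and $\mu=\theta-\eta$. For an integer $M$ with
$0\le M<k+1$, we set
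\begin{equation}\label{UM}
U_M(x)=\frac{e^{k\eta x}}{e^{kx/2}+(-1)^Me^{-kx/2}}
\prod_{l}\frac{\sinh(\frac x2+l\e)}{\cosh(\frac x2+l\e-\pi i\theta)},
\end{equation}
where $l$ runs over the $M$ numbers
$-\frac{M-1}2,-\frac{M-3}2,\ldots,\frac{M-1}2$. We define
\begin{equation}\label{zM}
z_M(N)=\frac1{N!}\int_{\R^N}
\det\left(\frac1{2\cosh(\frac{x_m-x_n}2-\pi i\theta)}\right)_{m,n=1}^N
\prod_{n=1}^NU_M(x_n)\,\frac{dx_n}{2\pi}
\end{equation}
and $\Xi_M(\kappa)=\sum_{N\ge0}z_M(N)\kappa^N$. We write
$\Xi_M(\kappa\,|\,\theta)$ when the dependence on $\theta$ is to be shown.

For integral $k$ and $\theta=\eta=0$, it is known by \cite{MP}, \cite{AHS},
\cite{H} that $z_M(N)$ is, up to a phase, the partition function of the
$U(N)_k\times U(N+M)_{-k}$ ABJ theory on $S^3$, divided by its value at $N=0$.
The parameters $\theta$ and $\eta$ give the deformation by two masses
considered in \cite{N2}.

\begin{thm}\label{ABJ}
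$(1)$ For any integer $M$ with $0<M<k$, we have
\begin{equation}\label{abj1}
\begin{split}
&2i\sin\frac{\pi M}k\;\Xi_{M+1}(i\kappa)\,\Xi_{M-1}(-i\kappa)\\
&\quad=e^{\frac{\pi iM}k}\,\Xi_M(e^{\pi i\lambda}\kappa)\,
\Xi_M(e^{-\pi i\lambda}\kappa)
-e^{-\frac{\pi iM}k}\,\Xi_M(-e^{\pi i\mu}\kappa)\,\Xi_M(-e^{-\pi i\mu}\kappa).
\end{split}
\end{equation}
$(2)$ At the boundary $M=0$, we have
\begin{equation}\label{abj2}
\begin{split}
&\frac\kappa k\;\Xi_1(i\kappa\,|\,\theta)\,\Xi_1(-i\kappa\,|-\theta)\\
&\quad=\Xi_0(e^{\pi i\lambda}\kappa)\,\Xi_0(e^{-\pi i\lambda}\kappa)
-\Xi_0(-e^{\pi i\mu}\kappa)\,\Xi_0(-e^{-\pi i\mu}\kappa).
\end{split}
\end{equation}
\end{thm}

\noindent
Equation \eqref{abj1} is the relation conjectured in \cite{N1}, \cite{N2}.
When $k$ is an integer, the system is closed by the known duality
\begin{equation}\label{dual}
\Xi_{k-M}(\kappa\,|\,\theta)=\Xi_M(E\kappa\,|-\theta),\qquad
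E=e^{2\pi ik\theta\eta},
\end{equation}
which we also verify in Section 5. It then determines all the integrals
\eqref{zM}.

\begin{cor}\label{exact}
Let $k$ be a positive integer, $0\le M\le k$, and
$\mathbb K=\mathbb Q(i,e^{\pi i/k})$. Then $z_M(N)$ is a Laurent polynomial in
$E$ with coefficients in $\mathbb K(e^{\pi i\theta},e^{\pi i\eta})$. It is
computed recursively in $N$ from \eqref{abj1}, \eqref{abj2} and \eqref{dual}.
At $\theta=\eta=0$, it is a polynomial in $1/\pi$ with coefficients in
$\mathbb K$.
\end{cor}

\noindent
Such exact values were computed for small $k$ in \cite{PY}, \cite{HO}, and the
recursion with masses was proposed in \cite{N2}.

\medskip\noindent{\em Example.}\quad
For $k=1$, the coefficients of $\kappa$ and $\kappa^2$ in \eqref{abj2}, together
with \eqref{dual}, give
\[
z_0(1)=\frac1{4\cos\pi\theta\,\cos\pi\eta},\qquad
z_0(2)=\frac{\sin2\pi\theta\eta}{2\sin2\pi\theta\,\sin2\pi\eta}\;z_0(1).
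\]
At $\theta=\eta=0$ we recover the known values $1/4$ and $1/(16\pi)$.

\medskip\noindent{\em Example.}\quad
For $\theta=\eta=0$, the coefficient of $\kappa$ in \eqref{abj1} reads
\[
z_{M-1}(1)-z_{M+1}(1)=2\cot\frac{\pi M}k\;z_M(1).
\]
For $k=4$ and $M=1$, this agrees with the values
\[
z_0(1)=\frac1{16},\qquad z_1(1)=\frac{\pi-2}{16\pi},\qquad
z_2(1)=\frac{4-\pi}{16\pi}.
\]

\section{Proof of Theorems \ref{main} and \ref{wron}}

The proof has two ingredients. One is a difference equation of the modified KP
hierarchy, which holds for arbitrary weights. The other is a similarity
condition, which is special to the weights \eqref{defV}. Reductions of this
kind were used for $q$-Painlev\'e systems in \cite{KNY}. Fredholm determinants
with Cauchy kernels were related to soliton hierarchies in \cite{TW}, \cite{W}.

Let $\Omega$ be the disjoint union of $r$ copies of $\R$. On the $j$-th copy we
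set
\[
u=e^{x-\pi i\theta_j},\qquad v=e^{x+\pi i\theta_j}.
\]
The kernel in \eqref{Xi} is then of Cauchy type:
\begin{equation}\label{cauchy}
K(\xi,\xi')=\frac{u(\xi)^{1/2}\,v(\xi')^{1/2}}{u(\xi)+v(\xi')}
\qquad(\xi,\xi'\in\Omega).
\end{equation}
We fix a measure $\nu$ on $\Omega$ with a continuous, exponentially decaying
density. For a bounded continuous function $f$ on $\Omega$, we set
\begin{equation}\label{tauf}
\tau[f]=\sum_{N\ge0}\frac1{N!}\int_{\Omega^N}
\det\bigl(K(\xi_m,\xi_n)\bigr)\prod_{n=1}^Nf(\xi_n)\,d\nu(\xi_n).
\end{equation}
We will take for $f$ products of the {\em Miwa factors}
\[
m_c=\frac{c-u}{c+v},
\]
where $c$ is such that $c+v$ does not vanish on $\Omega$. Note that
$m_0=-e^{-2\pi i\theta_j}$ is constant on each copy of $\R$. Multiplication by
$m_0$ is the shift of the discrete variable of the modified KP hierarchy.

\begin{lem}\label{mKP}
For distinct nonzero $a$, $b$, we have
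\begin{equation}\label{hirota}
(b-a)\,\tau[m_0]\,\tau[m_am_b]
=b\,\tau[m_a]\,\tau[m_bm_0]-a\,\tau[m_b]\,\tau[m_am_0].
\end{equation}
\end{lem}

\begin{lem}\label{even}
Suppose that $r=1$, $\theta_1=0$, and that $\nu$ is even. Let $\tau^\pm$ be
defined by \eqref{tauf} with the kernels \eqref{Kpm}. If $ab=1$, then
\begin{equation}\label{hirota2}
2\,\tau[m_a]=(1+b)\,\tau^+[-m_am_b]\,\tau^-[1]
+(1-b)\,\tau^-[-m_am_b]\,\tau^+[1].
\end{equation}
\end{lem}

\noindent
Both lemmas are proved in the Appendix. We now turn to the similarity
condition. From here on we assume $|\Im s|<d$.

\begin{lem}\label{sim}
The series \eqref{Xi} does not change if all the weights $V_j(x;s)$ are
replaced by $V_j(x+\e;s)$, or all by $V_j(x-\e;s)$.
\end{lem}

\noindent{\em Proof.}\quad
Replace each $V_j(x;s)$ by $V_j(x+t;s)$. By \eqref{domain} and the exponential
decay, every integral in \eqref{Xi} is holomorphic in $t$ for
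$|\Im t|<d+\pi/k-|\Im s|$. This strip contains $\pm\e$. The determinant in
\eqref{Xi} depends only on the differences $x_m-x_n$. Hence the integral is
constant for real $t$, and therefore in the whole strip. \qed

\medskip
These shifts of the weights are themselves produced by Miwa factors. Set
\begin{equation}\label{ab}
a=-ie^{-s},\qquad b=ie^{s}.
\end{equation}
Since $|\Im s|+\pi|\Re\theta_j|<\pi/2$, neither $a+v$ nor $b+v$ vanishes on
$\Omega$, and $a\ne b$.

\begin{lem}\label{miwa}
On the $j$-th copy of $\R$, we have
\begin{align}
m_a\,V_j(x;s-\e)&=-i\,e^{-\pi i\lambda_j}\,V_j(x+\e;s),\notag\\
m_b\,V_j(x;s-\e)&=i\,e^{-\pi i\mu_j}\,V_j(x-\e;s),\label{shifts}\\
m_am_b\,V_j(x;s-\e)&=e^{-2\pi i\theta_j}\,V_j(x;s+\e).\notag
\end{align}
\end{lem}

\noindent{\em Proof.}\quad
We drop the index $j$ and write $w_\pm=w_{\frac12\pm\theta}$. Formula
\eqref{wshift} gives
\begin{align*}
\frac{w_+(x+s+\e)}{w_+(x+s-\e)}
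&=ie^{\pi i\theta}\,\frac{1-ie^su}{1+ie^sv}=ie^{\pi i\theta}\,m_a,\\
\frac{w_-(x-s-\e)}{w_-(x-s+\e)}
&=-ie^{\pi i\theta}\,\frac{1+ie^{-s}u}{1-ie^{-s}v}=-ie^{\pi i\theta}\,m_b.
\end{align*}
We multiply $V(x;s-\e)=e^{k\eta x}w_+(x+s-\e)\,w_-(x-s+\e)$ by the first
quotient, by the second, and by both. The results are
$e^{-\pi i\eta}V(x+\e;s)$, $e^{\pi i\eta}V(x-\e;s)$ and $V(x;s+\e)$,
respectively. \qed

\medskip\noindent{\em Proof of Theorem \ref{main}.}\quad
On the $j$-th copy of $\R$ we take
\[
d\nu=-i\,e^{2\pi i\theta_j}\,\kappa_j\,V_j(x;s-\e)\,\frac{dx}{2\pi}.
\]
Recall that $2\theta_j=\lambda_j+\mu_j$. By Lemmas \ref{miwa} and \ref{sim},
the six $\tau$-functions in \eqref{hirota} are
\begin{align*}
\tau[m_0]&=\Xi(s-\e;i\kappa),&
\tau[m_am_b]&=\Xi(s+\e;-i\kappa),\\
\tau[m_a]&=\Xi(s;-e^{\pi i\mu}\kappa),&
\tau[m_bm_0]&=\Xi(s;-e^{-\pi i\mu}\kappa),\\
\tau[m_b]&=\Xi(s;e^{\pi i\lambda}\kappa),&
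\tau[m_am_0]&=\Xi(s;e^{-\pi i\lambda}\kappa).
\end{align*}
Dividing \eqref{hirota} by $i$ and using \eqref{ab}, we obtain \eqref{bil}.
\qed

\medskip\noindent{\em Proof of Theorem \ref{wron}.}\quad
We take the even measure $d\nu=i\kappa\,V_1(x;s-\e)\,dx/2\pi$. By Lemmas
\ref{miwa} and \ref{sim},
\begin{align*}
\tau[m_a]&=\Xi(s;\kappa),&\tau[m_b]&=\Xi(s;-\kappa),\\
\tau^\pm[1]&=\Xi^\pm(s-\e;i\kappa),&
\tau^\pm[-m_am_b]&=\Xi^\pm(s+\e;-i\kappa).
\end{align*}
Set $A_\pm=\Xi^\pm(s+\e;-i\kappa)\,\Xi^\mp(s-\e;i\kappa)$. Since $ab=1$, we can
apply Lemma \ref{even} both to $(a,b)$ and to $(b,a)$:
\[
2\,\Xi(s;\kappa)=(1+b)A_++(1-b)A_-,\qquad
2\,\Xi(s;-\kappa)=(1+a)A_++(1-a)A_-.
\]
It follows that $\Xi(s;\kappa)\pm b\,\Xi(s;-\kappa)=(1\pm b)A_\pm$, which is
\eqref{wr}. \qed

\section{Proof of Theorem \ref{ABJ} and Corollary \ref{exact}}

We keep the assumptions of Section 3. For a real number $t$ with $-1<t<k+1$,
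we set
\begin{equation}\label{Ut}
s_t=\frac{\pi i}2-t\e,\qquad
U_t(x)=e^{\pi ik\theta\eta}\,V(x-\pi i\theta;s_t).
\end{equation}

\begin{lem}\label{ident}
When $t$ is a nonnegative integer $M$, the function \eqref{Ut} coincides with
\eqref{UM}.
\end{lem}

\noindent{\em Proof.}\quad
By \eqref{defw} and \eqref{defV}, the function \eqref{Ut} is equal to
\[
e^{k\eta x}\,e^{kx/2-\pi iM\theta}\;
\frac{\Phi(x+\pi i-M\e)}{\Phi(x-\pi i+M\e)}\;
\frac{\Phi(x-2\pi i\theta+M\e)}{\Phi(x-2\pi i\theta-M\e)}.
\]
By \eqref{Phishift}, the two quotients are
\[
\frac{\prod_l(1-e^{x+2l\e})}{1+(-1)^Me^{kx}}
\qquad\text{and}\qquad
\frac1{\prod_l(1+e^{x-2\pi i\theta+2l\e})}.
\]
Rewriting the products in terms of $\sinh$ and $\cosh$, we obtain \eqref{UM}.
\qed

\medskip
We define $z_t(N)$ and $\Xi_t(\kappa)$ by \eqref{zM} for all these $t$. Since
$\pi i\theta$ is real, a translation of the variables gives
\begin{equation}\label{XiM}
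\Xi_t(\kappa)=\Xi(s_t;e^{\pi ik\theta\eta}\kappa).
\end{equation}
Cauchy's formula expresses the determinant in \eqref{zM} as
\begin{equation}\label{R}
\frac1{(2\cos\pi\theta)^N}\prod_{m<n}R(x_m-x_n),\qquad
R(x)=\frac{\sinh^2\frac x2}
{\cosh(\frac x2-\pi i\theta)\cosh(\frac x2+\pi i\theta)}.
\end{equation}
In particular it is even in $\theta$. The weight $V(x;s)$ is invariant under
$(s,\theta)\mapsto(-s,-\theta)$, and $s_{k-t}=-s_t$. Hence \eqref{XiM} implies
the duality \eqref{dual}.

\medskip\noindent{\em Proof of Theorem \ref{ABJ}.}\quad
We have $d=\pi/2$, $s_t\mp\e=s_{t\pm1}$ and $e^{s_t}=ie^{-\pi it/k}$. Therefore
Theorem \ref{main} gives \eqref{abj1} with $M$ replaced by any real $t$ such
that $0<t<k$. This proves (1).

For (2) we let $t\to+0$, coefficient by coefficient. Set $\delta=\pi t/k$. Only
the factor $\Xi_{t-1}$ becomes singular, and it suffices to show that
\begin{equation}\label{limit}
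\lim_{t\to+0}\ \sin\delta\;\Xi_{t-1}(\kappa)
=\frac\kappa{2k}\;\Xi_1(\kappa\,|-\theta).
\end{equation}
At $s=s_t$ we have $a=-e^{i\delta}$ and $b=-e^{-i\delta}$. The third formula of
\eqref{shifts} then becomes
\begin{equation}\label{pinch}
U_{t-1}(x)=\frac{\cosh(x-2\pi i\theta)+\cos\delta}{\cosh x-\cos\delta}\;
U_{t+1}(x).
\end{equation}
For small $t$ this gives, with a constant $C$ independent of $t$,
\[
|U_{t-1}(x)|\le C\,\frac{1+x^2}{x^2+\delta^2}\;e^{-k|x|/2}.
\]

Let $N\ge1$. By symmetry, the integral defining $z_{t-1}(N)$ is $N$ times the
integral over the region where $|x_1|\le|x_n|$ for all $n$. We have
$0\le R\le1$ everywhere, and $R(x_1-x_n)\le C\min(1,x_n^2)$ in this region.
After the substitution $x_1=\delta y$, the integrand multiplied by
$\sin\delta$ is therefore bounded by a constant times
\[
\frac1{1+y^2}\prod_{n\ge2}e^{-k|x_n|/2},
\]
and we may pass to the limit under the integral sign. The variable $y$
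contributes the factor
\[
\frac1{2\cos\pi\theta}\int_\R\frac{4\cos^2\pi\theta\;U_1(0)}{1+y^2}\,
\frac{dy}{2\pi}=\cos\pi\theta\;U_1(0)=\frac1{2k}.
\]
Each of the other $N-1$ variables acquires the weight
\[
R(x)\,\frac{\cosh^2(\frac x2-\pi i\theta)}{\sinh^2\frac x2}\,U_1(x)
=\frac{e^{k\eta x}}{2\sinh\frac{kx}2}\;
\frac{\sinh\frac x2}{\cosh(\frac x2+\pi i\theta)},
\]
which is $U_1(x)$ with $\theta$ replaced by $-\theta$. Since \eqref{R} is even
in $\theta$, we obtain \eqref{limit}. \qed

\medskip\noindent{\em Proof of Corollary \ref{exact}.}\quad
Set $\mathbb F=\mathbb K(e^{\pi i\theta},e^{\pi i\eta})$. The ring
$\mathbb F[E^{\pm1}]$ is stable under $\theta\mapsto-\theta$. Suppose that it
contains $z_M(n)$ for all $0\le M\le k$ and $n<N$.

The coefficient of $\kappa^N$ in \eqref{abj2} shows that
\[
\bigl(\cos\pi N\lambda-(-1)^N\cos\pi N\mu\bigr)\,z_0(N)\in\mathbb F[E^{\pm1}].
\]
The first factor is a nonzero element of $\mathbb F$. Hence $z_0(N)$ belongs to
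the ring, and so does $z_k(N)$ by \eqref{dual}. The coefficients of $\kappa^N$
in \eqref{abj1} then form a tridiagonal linear system over $\mathbb F$ for
$z_1(N),\ldots,z_{k-1}(N)$. Its determinant is a polynomial of degree exactly
$k-1$ in $\cos\pi N\lambda$, with coefficients independent of $\lambda$, and so
it is nonzero. This completes the induction.

For the last assertion, we restrict to the line $\pi i\theta=h$,
$\pi i\eta=ch$ with $h$ real. Here $c$ is an integer so large that none of the
finitely many denominators vanishes identically on the line. These denominators
become nonzero elements of $\mathbb K[[h]]$, while $E=\exp(2kch^2/\pi i)$.
Hence $z_M(N)$ is a Laurent series in $h$ with coefficients in
$\mathbb K[1/\pi]$. The integral \eqref{zM} is continuous at $h=0$, so its value
there is the constant term of this series. \qed

\medskip\noindent{\em Remark.}\quad
Our argument uses the explicit inverse of $\sO_0$. It does not cover general
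Newton polygons, nor parallelograms with further terms on the boundary. In
particular, the conjecture of \cite{BGKNT} on the sixth $q$-Painlev\'e equation
is not settled here.

\appendix
\section{Appendix}

We collect here the properties of the quantum dilogarithm which were used
above, and prove Lemmas \ref{mKP} and \ref{even}.

\subsection{The quantum dilogarithm}
For $|\Im x|<\pi+\pi/k$, set
\[
\Phi(x)=\exp\int_{\R+i0}\frac{e^{-ixt/\pi}}{4\sinh t\,\sinh(t/k)}\,\frac{dt}t .
\]
In the usual notation this is $\Phi_{\mathsf b}(\mathsf bx/2\pi)$ with
$\mathsf b=\sqrt k$. The following facts can be found in \cite{FKV}. The
function $\Phi$ is meromorphic in $\mathbb C$. Its poles lie in
$\Im x\ge\pi+\pi/k$ and its zeros in $\Im x\le-\pi-\pi/k$. It satisfies
\begin{gather}
\Phi(x-\e)=(1+e^x)\,\Phi(x+\e),\qquad
\Phi(x-\pi i)=(1+e^{kx})\,\Phi(x+\pi i),\label{Phishift}\\
\Phi(x)\,\Phi(-x)=\Phi(0)^2\,e^{ikx^2/4\pi}.\label{Phiinv}
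\end{gather}
Finally, $\Phi(x)\to1$ as $\Re x\to-\infty$, uniformly in horizontal strips.

\begin{lem}\label{lemw}
Let $0<\Re\alpha<1$. The function $w_\alpha$ is even, and is holomorphic for
$|\Im x|<\pi(1-\Re\alpha)+\pi/k$. In closed substrips it is
$O(e^{-k\Re\alpha\,|x|/2})$. Furthermore,
\begin{equation}\label{wshift}
\frac{w_\alpha(x+\e)}{w_\alpha(x-\e)}
=e^{\pi i\alpha}\,\frac{1+e^{x-\pi i\alpha}}{1+e^{x+\pi i\alpha}}.
\end{equation}
\end{lem}

\noindent{\em Proof.}\quad
Evenness follows from \eqref{Phiinv}, and holomorphy from the location of the
zeros and poles. The estimate is clear for $\Re x\to-\infty$, and extends to
$\Re x\to+\infty$ by evenness. Formula \eqref{wshift} follows from the first
equation of \eqref{Phishift}. \qed

\subsection{$\tau$-Functions of Cauchy type}
Lemma \ref{mKP} is a case of the difference equation of R.\,Hirota and
T.\,Miwa \cite{Mi}. Lemma \ref{even} is a variant for even weights.

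Each term of \eqref{tauf} is the integral of a bounded continuous function. It
is therefore the limit of the same term for Riemann sums of $\nu$, which can be
chosen even if $\nu$ is even. Comparing the terms of each degree in $\nu$, we
see that it is enough to prove the two lemmas for finitely supported measures.
In that case
\[
\tau[f]=\det(1+DfK),
\]
where $K$ is a finite matrix, and $D$, $f$ are the diagonal matrices of the
masses and of the values of $f$. The identities are polynomial in $D$, so we
may assume that $1+DK$ is invertible.

Consider any kernel of the form $K(\xi,\xi')=g(\xi)g'(\xi')/(u(\xi)+v(\xi'))$.
Set $G=(1+DK)^{-1}D$, and denote by $\langle\ ,\ \rangle$ the standard bilinear
form. For a polynomial $\ell$ we define
\[
\Lambda_c(\ell)=\ell(c)-\Bigl\langle\frac{g'}{c+v},\;G\,g\,\ell(u)\Bigr\rangle .
\]

\begin{lem}
For $a\ne b$, we have
\begin{equation}\label{rank}
\frac{\tau[m_a]}{\tau[1]}=\Lambda_a(1),\qquad
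\frac{\tau[m_am_b]}{\tau[1]}
=\frac{\Lambda_a(1)\Lambda_b(u)-\Lambda_b(1)\Lambda_a(u)}{b-a}.
\end{equation}
\end{lem}

\noindent{\em Proof.}\quad
Conjugating by a diagonal matrix, we move the denominators of the Miwa factors
to the right of $K$. Then we use the partial fractions
\begin{align*}
\frac{a-u}{(u+v)(a+v)}&=\frac1{u+v}-\frac1{a+v},\\
\frac{(a-u)(b-u)}{(u+v)(a+v)(b+v)}
&=\frac1{u+v}-\frac{\ell_a(u)}{a+v}-\frac{\ell_b(u)}{b+v},
\end{align*}
where $\ell_a(u)=(b-u)/(b-a)$ and $\ell_b(u)=(u-a)/(b-a)$. They show that
$1+DK$ is perturbed by a matrix of rank at most one or two, respectively. The
quotients of the determinants are $\Lambda_a(1)$ and
$\det(\Lambda_c(\ell_{c'}))_{c,c'\in\{a,b\}}$. Passing from the basis
$\ell_a,\ell_b$ to the basis $1,u$, we obtain \eqref{rank}. \qed

\medskip\noindent{\em Proof of Lemma \ref{mKP}.}\quad
By \eqref{rank}, the sum
\[
(b-c)\,\tau[m_a]\,\tau[m_bm_c]+(c-a)\,\tau[m_b]\,\tau[m_cm_a]
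+(a-b)\,\tau[m_c]\,\tau[m_am_b]
\]
is $-\tau[1]^2$ times the determinant with the three rows
$(\Lambda_z(1),\Lambda_z(1),\Lambda_z(u))$, $z=a,b,c$. Hence it vanishes. The
case $c=0$ is \eqref{hirota}. \qed

\medskip\noindent{\em Proof of Lemma \ref{even}.}\quad
Here $u=v=e^x$ and $g=g'=e^{x/2}=g_++g_-$. Set $X=\cosh x$ and $c=(a+b)/2$.
Since $ab=1$, we have
\[
-m_am_b=\frac{c-X}{c+X},\qquad
\frac{e^{x/2}}{a+e^x}=\frac{(1+b)\,g_++(1-b)\,g_-}{2(c+X)}.
\]
Thus $-m_am_b$ is a Miwa factor for the kernels $K_\pm$, which are of Cauchy
type in the variable $X$. The matrix $K$ acts as $K_+$ on even functions and as
$K_-$ on odd functions. Hence the first formula of \eqref{rank} gives
\[
\frac{\tau^\pm[-m_am_b]}{\tau^\pm[1]}=1-\rho_\pm,\qquad
\rho_\pm=\Bigl\langle\frac{g_\pm}{c+X},\;G\,g_\pm\Bigr\rangle .
\]
Since $G$ preserves parity, the same formula for $K$ gives
\[
\frac{\tau[m_a]}{\tau[1]}=1-\frac{1+b}2\,\rho_+-\frac{1-b}2\,\rho_-
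=\frac{1+b}2\,(1-\rho_+)+\frac{1-b}2\,(1-\rho_-).
\]
Multiplying by $2\tau[1]=2\tau^+[1]\,\tau^-[1]$, we obtain \eqref{hirota2}. \qed

\end{document}
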